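\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newcommand{\C}{{\bf C}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\Fil}{\mathrm{Fil}}

\title{\sc On the degrees of polynomial integrals of algebraic conservative systems on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract.} {\small The classical integrable conservative systems with two degrees of freedom are given by algebraic formulas, and their integrals have degree $1,2,3,4$ or $6$ in momenta. We prove that, under two non-degeneracy conditions, an irreducible integral of an algebraic system can have no other degree. The conditions hold on $S^2$ whenever the leading coefficient of the integral has simple zeros. We also treat rational potentials on the round sphere and systems of the type of Kovalevskaya. The proof uses the mixed Hodge structure of a cyclic cover of the complex energy level.}

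\section{Introduction}

Consider a conservative system $H=K+U$ on a connected surface $S$, where $K$ is the kinetic energy of a Riemannian metric and $U$ is a potential. Let $F$ be a real function, polynomial in momenta, which is preserved by the flow on an energy level $H=E$. On each fibre of this level $F$ is a trigonometric polynomial in the direction of the momentum. We call its degree $n$ the {\it degree of $F$ on the level}. It is the usual degree if the leading term of $F$ is not divisible by $K$.

We call $F$ {\it reducible} on the level if over some open subset of $S$ the level carries an integral of degree between $1$ and $n-1$. Otherwise $F$ is {\it irreducible}. For analytic systems on $S^2$ with $E>\max U$ local integrals extend to the whole sphere, since they are parallel sections of an analytic connection \cite{KM}. So there this is the usual notion.

We say that the pair $H,F$ is {\it algebraic} if there are independent functions $x_1,x_2$, real-analytic on $S$ outside a finite set, such that in the coordinates $x_1,x_2$ the coefficients of $H$ and $F$ are algebraic functions. The coefficients may have singularities. The functions $x_i$ may be Cartesian coordinates, exponentials, trigonometric functions, and so on.

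\medbreak
The cases of Goryachev--Chaplygin and Kovalevskaya are algebraic systems on $S^2$ with integrals of degrees three and four. Further systems with these degrees were found by Selivanova \cite{Se}, by Dullin and Matveev \cite{DM}, and by Hadeler and Selivanova \cite{HS}, whose Hamiltonians are algebraic in the variables $u$ and $\cos\varphi$. In the plane there are also integrals of degree six \cite{Hi,PT}. In particular, the periodic Toda lattices of types $A_2,B_2,G_2$ have integrals of degrees $3,4,6$ \cite{Bo}.

Bolsinov, Kozlov and Fomenko \cite{BKF} conjectured that on $S^2$ the degree of an irreducible integral is at most four. For smooth metrics this is false: Kiyohara \cite{Ki} constructed integrals of arbitrarily high degree, and Matveev \cite{Ma} proved their irreducibility. Local examples of high degree come from the generalized hodograph method \cite{PTs,Ag}. So a bound is possible only in a restricted class. The earlier restrictions concern special potentials, such as sums of exponentials \cite{KT}, or integrals of a fixed low degree \cite{Hi,NY}.

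\medbreak
Our purpose is to obtain a restriction for {\it algebraic systems with an arbitrary metric and potential}. Every integral determines a flat coordinate $Z$ and $2n$ Riemann invariants; they are recalled below. We prove that if $Z$ is transcendental and no Riemann invariant is constant, then {\it an irreducible integral has degree $1,2,3,4$ or $6$} (Theorem \ref{main}). For large $n$, about half of the Riemann invariants may even be constant. If the condition on $Z$ is replaced by a condition on the complex Liouville tori, we obtain $n\le12$ (Theorem \ref{twelve}).

In Section 3 we check the conditions. The list $1,2,3,4,6$ then holds for every algebraic system on $S^2$ for which the leading coefficient of $F$ has simple zeros (Theorem \ref{sphere}). It also holds for rational potentials on the round sphere, and for algebraic systems with the symmetries of the case of Kovalevskaya (Theorem \ref{classes}).

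The list arises as the set of $n$ at which Euler's function is at most $2$. The idea of restricting a weight by means of the Galois conjugates of a root of unity is known from the theory of Coulomb branches \cite{AM,CDMM}, and cyclic covers are a standard tool of Hodge theory. The new step is to turn each conjugate into an integral of smaller degree.

The results do not cover non-algebraic systems, or algebraic systems which violate the conditions. We also do not decide whether the degree six occurs for an algebraic system without singularities on $S^2$.

\section{Restrictions on the degree}

We will use the following results of Deligne \cite{De}; see also \cite{PS}. Let $V$ be a smooth complex algebraic variety, and let $\bar V$ be a smooth compactification whose boundary has normal crossings. A regular form on $V$ is {\it logarithmic} if it has at most logarithmic poles along the boundary. This does not depend on $\bar V$ and is preserved by pull-back.

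\begin{theo}\label{del}
(i) $H^k(V,\Q)$ carries a functorial mixed Hodge structure $(W,\Fil)$, with types $(p,q)$ such that $p,q\le k\le p+q$. Kernels and images of morphisms are mixed Hodge structures, and morphisms are strictly compatible with $\Fil$.

(ii) Logarithmic $k$-forms are closed, and they map isomorphically onto $\Fil^kH^k(V,\C)$. Such a form lies in $W_k$ if and only if it is regular on $\bar V$.

(iii) If $V=V'\setminus\Delta$ with $V'$ smooth and $\Delta$ a smooth divisor, then the residue $H^2(V)\to H^1(\Delta)$ is a morphism of type $(-1,-1)$.

(iv) For a morphism from a smooth projective variety onto ${\bf P}^1$, the restriction of cohomology to a smooth fibre has as its image the classes invariant under monodromy.
\end{theo}

Fix an algebraic pair $H,F$ and a level $H=E$ on which $F$ has degree $n\ge1$. In a conformal coordinate $z$ the level is $p_zp_{\bar z}=\lambda$, and with $P=p_z$ we have on it
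\begin{equation}\label{F}
F=\sum_{l=-n}^{n}a_lP^l,\qquad a_n=a(z),\quad a_{-n}=\overline{a(z)}\,\lambda^n .
\end{equation}
The function $a$ is holomorphic, and $a(z)\partial_z^n$ does not depend on the coordinate \cite{Bi,Ko}. The {\it flat coordinate} of $F$ is
$$Z=\int a(z)^{-1/n}dz .$$
We say that $Z$ is {\it transcendental} if it is not an algebraic function of $x_1,x_2$. For example, in the case of Kovalevskaya $Z=\varphi+iy$, where $\varphi$ is the longitude.

As a function of $P\in\C^*$, the Laurent polynomial (\ref{F}) has $2n$ critical points, counted with multiplicity. Its critical values are functions on the surface. They are the {\it Riemann invariants} of the quasi-linear system for the coefficients of $F$, see \cite{BM}. We denote by $\nu$ the number of those which are constant.

\medbreak
Let $M$ be a smooth affine complex surface whose function field is a finite extension of $\C(x_1,x_2)$ containing the coefficients of $H$ and $F$ and the slopes of the two null directions. After removing a curve from $M$, we have a regular null coframe $\varepsilon_+,\varepsilon_-$, and the complex energy level becomes $N=M\times\C^*$. Its canonical form is
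$$\theta=P\varepsilon_++\lambda P^{-1}\varepsilon_- .$$
Now $P$, $\lambda$ and $a_l$ refer to this coframe. They are regular, we may assume that $\lambda$ and $a_{\pm n}$ have no zeros, and $dZ=a_n^{-1/n}\varepsilon_+$.

Put $\omega=d\theta$ and let $X$ be the Hamiltonian vector field on $N$. Neither of them has zeros, and
$$\iota_X\omega=0,\qquad XF=0,\qquad dF\wedge\omega=0 .$$

We say that a tensor on $N$ has {\it order} at most $s$ at the end $P=\infty$ if its coefficients with respect to $\varepsilon_+,\varepsilon_-,dP/P$ and the dual frame are $O(|P|^s)$. At the end $P=0$ we require $O(|P|^{-s})$. Orders can be computed in the local null coordinates $z,\bar z$, in which $X$ is, up to a function on $M$,
$$\lambda P^{-1}\partial_z+P\,\partial_{\bar z}+\lambda_z\,\partial_P .$$
Thus at both ends $X$ and $\omega$ have order exactly $1$, and $dF$ has order exactly $n$.

\begin{prop}\label{order}
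Let $\Omega$ be a closed regular $2$-form on $N$ with $dF\wedge\Omega=0$, of order at most $s$ at both ends. If $\nu<2(n-1-s)$, then $\Omega=G\omega$, where $G$ is a regular function on $N$ with $XG=0$. At each end the order of $G$ is one less than that of $\Omega$.
\end{prop}

\noindent{\em Proof.}
Contracting $dF\wedge\Omega=0$ with $X$, we get $dF\wedge\iota_X\Omega=0$. Hence
$$\iota_X\Omega=h\,dF$$
with a rational function $h$, of order at most $s+1-n$ at both ends.

Restrict $h$ to a general fibre $\C^*$ of $N\to M$. Its poles lie on divisors of $N$ along which $dF$ vanishes. On such a divisor $F$ is constant, and the order of the pole is at most the order of vanishing of $\partial F/\partial P$. So $h$ has at most $\nu$ poles on the fibre. At $P=0$ and $P=\infty$ together it has at least $2(n-1-s)>\nu$ zeros. Therefore $h=0$.

The $2$-forms on a threefold which are annihilated by $X$ form a line bundle, and $\omega$ generates it. So $\Omega=G\omega$ with $G$ regular. From $d\Omega=0$ we get $dG\wedge\omega=0$, that is, $XG=0$.
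\hfill$\Box$

\medbreak
The function $G$ is a Laurent polynomial in $P$, and $P^{-1}$ is linear in momenta on the level. So the real and imaginary parts of $G$ are polynomial integrals over an open subset of $S$.

We will find forms $\Omega$ on cyclic covers. Let $V\supset N$ be a smooth variety to which $F$ extends as a regular function. Adding a constant to $F$, we assume that $0$ is a regular value. Then
$$V_d=\{(x,w)\in V\times\C:\ w^d=F(x)\}$$
is smooth. An element on which the transformation $w\mapsto e^{2\pi i/d}w$ acts by the factor $e^{-2\pi it/d}$ will be said to have {\it character} $t$.

Outside a finite set of values, $w:V_d\to\C$ is a locally trivial fibration. Hence the kernel
$${\cal A}=\ker\big(H^2(V_d,\Q)\to H^2(\mbox{general fibre},\Q)\big)$$
does not depend on the fibre. It is a mixed Hodge substructure, invariant under ${\bf Z}_d$.

\begin{prop}\label{cover}
Let $1\le t\le d-1$. If $\Omega$ is a closed regular $2$-form on $V$ with $dF\wedge\Omega=0$, then $w^{-t}\Omega$ is closed and regular on $V_d$, and its class lies in ${\cal A}_\C$. The elements of character $t$ in $\Fil^2{\cal A}$ are exactly those of these forms which are logarithmic. For them $\Omega$ has order at most $nt/d$ at both ends.
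\end{prop}

\noindent{\em Proof.}
Near $F=0$ we have $\Omega=dF\wedge\beta$ with $\beta$ regular. So $w^{-t}\Omega$ is a constant multiple of $w^{d-1-t}dw\wedge\beta$, and it is regular. It is closed and vanishes on the general fibres.

Conversely, an element of $\Fil^2{\cal A}$ is a logarithmic form $\Omega'$. Its restriction to a general fibre is a logarithmic form with zero class, so it vanishes by Theorem \ref{del}(ii). Thus $dw\wedge\Omega'=0$. If $\Omega'$ has character $t$, then $w^t\Omega'$ is closed, regular and invariant, so it comes from a form $\Omega$ on $V$.

Finally, $\Omega'$ has at most logarithmic poles along the divisors over $P=\infty$ and $P=0$, and there $w^t$ has order $nt/d$.
\hfill$\Box$

\begin{prop}\label{galois}
Let ${\bf Z}_d$ act on a rational vector space $B$, and let $B'\subset B_\C$ be an invariant subspace with $B'+\overline{B'}=B_\C$. Suppose that a character of order $r$ occurs in $B_\C$. Then for every $j$ prime to $r$ at least one of the characters $jd/r$ and $d-jd/r$ occurs in $B'$.
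\end{prop}

\noindent{\em Proof.}
The characteristic polynomial of the generator is rational, so all characters of order $r$ occur in $B_\C$. Each of them occurs in $B'$ or in $\overline{B'}$.
\hfill$\Box$

\medbreak
For $n\notin\{1,2,3,4,6\}$ let $j(n)$ be the largest integer below $n/2$ which is prime to $n$. It equals $(n-1)/2$, $n/2-1$ or $n/2-2$, according as $n$ is odd, divisible by $4$, or twice an odd number. In all cases
$$2j(n)-2\ \ge\ \max(2,\,n-6).$$
We are ready for the main results.

\begin{theo}\label{main}
Let $H,F$ be an algebraic pair, and let $F$ have degree $n\notin\{1,2,3,4,6\}$ on the level $H=E$. Put $j=j(n)$. Assume that $Z$ is transcendental and that $\nu<2j-2$. Then $F$ is reducible: there is an integral of degree $j-1$ or $n-j-1$ on this level.

In particular, an irreducible integral with transcendental flat coordinate and non-constant Riemann invariants has degree $1,2,3,4$ or $6$.
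\end{theo}

\noindent{\em Proof.}
Take $V=N$ and $d=n$. In the variables $v=1/P$ and $\eta=w/P$, the cover $N_n$ is the part $v\ne0$ of the smooth variety
$$\eta^n=a_n+a_{n-1}v+\dots+a_{-n}v^{2n}$$
in $M\times\C^2$. The divisor $v=0$ is the unramified cover $\hat M=\{\eta^n=a_n\}$ of $M$. The group ${\bf Z}_n$ acts on it, and $dZ=\eta^{-1}\varepsilon_+$ is a closed regular form of character $1$ on $\hat M$.

The class of $dZ$ in $H^1(\hat M,\C)$ is not zero. Indeed, $\hat M$ is affine, so by Grothendieck's comparison theorem a regular form with zero class has a regular primitive. But $Z$ is transcendental.

Let $B\subset H^1(\hat M,\Q)$ be the image of ${\cal A}$ under the residue along $\hat M$. It is a ${\bf Z}_n$-invariant mixed Hodge substructure. Its types are among $(1,0)$, $(0,1)$, $(1,1)$, so
$$B_\C=\Fil^1B+\overline{\Fil^1B}.$$

Near $\hat M$ we use $u=1/w$ as the transversal coordinate. Then $\theta=u^{-1}dZ+(\mbox{regular terms})$, and
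$$w^{-1}\omega=-\frac{du}{u}\wedge dZ+(\mbox{regular terms}).$$
By Proposition \ref{cover} the class of $w^{-1}\omega$ lies in ${\cal A}_\C$. So $B_\C$ contains the non-zero class of $dZ$, whose character has order $n$.

By Proposition \ref{galois}, $\Fil^1B$ contains a non-zero element of character $t$, where $t=j$ or $t=n-j$. By strictness it is the residue of an element of $\Fil^2{\cal A}$, which we may take of the same character. Write this element as $w^{-t}\Omega$, according to Proposition \ref{cover}. The form $\Omega$ has order at most $t$ at both ends. At $P=\infty$ its order is exactly $t$, because the residue is not zero.

Since $t\le n-j$, we have
$$\nu<2(j-1)\le2(n-1-t).$$
Proposition \ref{order} gives an integral $G$ of order exactly $t-1$ at $P=\infty$ and at most $t-1$ at $P=0$. Its real or imaginary part has degree $t-1$, and $1\le t-1\le n-3$.
\hfill$\Box$

\medbreak
The coordinate $Z$ can be algebraic. This happens, for instance, for a polynomial potential in the plane if the leading term of $F$ has constant coefficients. In such cases we use the complex Liouville tori instead.

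Let $\bar L$ be a smooth projective model of a general level surface $\{F=k\}\subset N$. Denote by $2q$ the dimension of the quotient of $H^1(\bar L,\Q)$ by the classes invariant under the monodromy in $k$. For example, $q\ge2$ if these surfaces cover open parts of abelian surfaces whose family has no fixed part.

\begin{theo}\label{twelve}
Let $H,F$ be an algebraic pair, and let $F$ be irreducible of degree $n$ on the level $H=E$. If $\nu=0$ and $q\ge2$, then $n\le12$.
\end{theo}

\noindent{\em Proof.}
Choose a smooth projective variety $\bar N\supset N$ on which $F$ extends to a morphism to ${\bf P}^1$, such that the fibre $\sum m_i\Delta_i$ over $\infty$ has normal crossings. Let $V$ be the complement of this fibre, and let $d$ be a common multiple of $n$ and all $m_i$.

For $\tau=t/d$ with $0\le t<d$, consider the closed regular $2$-forms $\Omega$ on $V$ with $dF\wedge\Omega=0$. Let ${\cal S}_\tau$ consist of those which, as sections of the logarithmic bundle, have a pole of order at most $\tau m_i$ along each $\Delta_i$. Call $\tau>0$ a {\it jump} if ${\cal S}_\tau\ne{\cal S}_{\tau-1/d}$. We establish three facts.

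\medbreak
(1) {\it If a jump has denominator $r$ in lowest terms, then for each $j$ prime to $r$ with $0<j<r$, one of $j/r$ and $1-j/r$ is a jump.}

Logarithmic forms pull back to logarithmic forms, and $w^t$ has a pole of order $\tau m_i$ along $\Delta_i$. So $w^{-t}\Omega$ is logarithmic on $V_d$ if and only if $\Omega\in{\cal S}_\tau$.

The form $w^{-t}\Omega$ is regular on a smooth compactification if and only if all the inequalities for the orders are strict. Indeed, if they are strict, it is locally a logarithmic form multiplied by a function vanishing on the boundary. For the converse, note that at a general point of the boundary a regular form divisible by $dw$ vanishes as a section of the logarithmic bundle. Since $m_i$ divides $d$, strictness means that $\Omega\in{\cal S}_{\tau-1/d}$.

By Proposition \ref{cover} and Theorem \ref{del}(ii), $t/d$ is therefore a jump exactly when the character $t$ occurs in $\Fil^2({\cal A}/W_2{\cal A})$. The types of ${\cal A}/W_2{\cal A}$ are among $(2,1)$, $(1,2)$, $(2,2)$, so Proposition \ref{galois} applies.

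\medbreak
(2) {\it For $\tau<1-1/n$ we have $\dim{\cal S}_\tau\le1$.}

A form $\Omega\in{\cal S}_\tau$ has order at most $n\tau<n-1$ at both ends. By Proposition \ref{order} it equals $G\omega$, where $G$ is an integral of degree less than $n$. Since $F$ is irreducible, $G$ is constant.

\medbreak
(3) {\it We have $\dim{\cal S}_{1-1/d}\ge q$.}

Let $\bar L$ be the fibre of $\bar N$ over a general value $k$. The Gysin map $H^1(\bar L)\to H^3(\bar N)$ is dual to the restriction $H^3(\bar N)\to H^3(\bar L)$. By Theorem \ref{del}(iv) and the hard Lefschetz theorem, its kernel has dimension $2q$. So the kernel contains $q$ independent holomorphic $1$-forms. By the residue sequence, they are the residues of $2$-forms on $\bar N$ with a logarithmic pole along $\bar L$.

The restriction of such a $2$-form to another smooth fibre is invariant under monodromy. By Theorem \ref{del}(iv) we can make this restriction zero by subtracting a holomorphic form on $\bar N$. The resulting forms $\Omega$ are closed and satisfy $dF\wedge\Omega=0$. They are regular along $\Delta_i$, so they vanish there as sections of the logarithmic bundle. Hence $(F-k)\Omega$ is regular on $V$ and has a pole of order at most $m_i-1\le(1-1/d)m_i$ along $\Delta_i$. This proves (3).

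\medbreak
Suppose that $n\ge13$. By (2) and (3) there is a jump in $[1-1/n,1)$. Its denominator $r$ is at least $n$. There are two integers prime to $r$ in the interval $(r/13,r/2)$:
\begin{itemize}
\item for odd $r$, take $(r-1)/2$ and the integer among $(r\pm1)/4$;
\item for $r=2r'$ with $r'$ odd, take $r'-2$ and $r'-4$;
\item for $r$ divisible by $4$, at least four integers in $(0,r/2)$ are prime to $r$, and they are symmetric about $r/4$.
\end{itemize}
By (1) these integers give two different jumps smaller than $1-1/13\le1-1/n$. This contradicts (2).
\hfill$\Box$

\section{The case of the sphere}

On $S^2$ a non-zero holomorphic tensor $a(z)\partial_z^n$ has $2n$ zeros, counted with multiplicity. Both conditions of Theorem \ref{main} can be checked by means of these zeros.

\begin{prop}\label{Z}
Let $S=S^2$ and let $a(z)\partial_z^n$ be holomorphic on the whole sphere. If $Z$ is algebraic, then the divisor of $a$ is $(n-k)q_0+(n+k)q_1$ for two distinct points $q_0,q_1$ and some $k>0$.
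\end{prop}

\noindent{\em Proof.}
An algebraic relation between $x_1,x_2$ and $Z$ persists under analytic continuation, so $Z$ has finitely many branches. Let $C$ be a component of the compact curve $\eta^n=a(z)$. It is a cyclic cover of $S^2$ of some degree $n'$. The form $dZ$ has no periods on $C$, so $Z$ is meromorphic on $C$.

The covering group acts on $dZ$ by a character. After adding a constant to $Z$, we may assume that $R=Z^{n'}$ is a rational function on $S^2$. The tensor $dZ^n=dz^n/a$ has no zeros, so the only possible critical values of $R$ are $0$ and $\infty$. Hence $R=z^l$ with $l>0$ in a suitable coordinate, and $a=const\cdot z^{n-k}$ with $k=nl/n'$.
\hfill$\Box$

\begin{prop}\label{zeros}
Let $H$ and $F$ be real-analytic on $S^2$, let $E>\max U$, and let $a$ have $m$ distinct zeros. Then $\nu\le2n-m$.
\end{prop}

\noindent{\em Proof.}
Extend $H$ and $F$ to a complex neighbourhood of $S^2$. Add the sections $P=\infty$ and $P=0$ to the energy level, so that it becomes a ${\bf P}^1$-bundle. Let $\Delta$ be the closure of the divisor of zeros of $dF$, without the components consisting of fibres. If $F-const$ vanishes to order $\mu$ along a component, then $dF$ and $\partial F/\partial P$ both vanish there to order $\mu-1$. So $\Delta$ has degree $\nu$ on the fibres.

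With $v=1/P$ we have
$$v^n\,dF=-n\,a(z)\frac{dv}{v}+a'(z)\,dz+O(v).$$
Hence the restriction of a local equation of $\Delta$ to $v=0$ divides both $a$ and $a'$. It follows that the Chern number of ${\cal O}(\Delta)$ on the section $P=\infty$ over $S^2$ is at most $2n-m$ in absolute value. The same holds for the section $P=0$.

Now $P$ is a fibre coordinate in a line bundle of degree $\pm2$ over $S^2$. Therefore the two Chern numbers differ by $\pm2\nu$, and $2\nu\le2(2n-m)$.
\hfill$\Box$

\begin{theo}\label{sphere}
Let $H,F$ be an algebraic pair which is real-analytic on $S^2$, and let $F$ be irreducible of degree $n$ on a level $E>\max U$. If the zeros of $a$ are simple, then $n\in\{1,2,3,4,6\}$. More generally, for any other $n$ the number of distinct zeros of $a$ is at most $2n-2j(n)+2\le n+6$.
\end{theo}

\noindent{\em Proof.}
Let $n\notin\{1,2,3,4,6\}$ and $m>2n-2j(n)+2$. Then $m\ge3$, so $Z$ is transcendental by Proposition \ref{Z}. By Proposition \ref{zeros} we have $\nu<2j(n)-2$. So $F$ is reducible by Theorem \ref{main}.
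\hfill$\Box$

\medbreak
For $U=0$ this is a statement about geodesic flows. An analytic metric on $S^2$ with an irreducible integral of degree five or at least seven, for which $a$ has simple zeros, cannot be written together with its integral by algebraic formulas.

\medbreak
In the case of Kovalevskaya and in the examples of \cite{HS}, the tensor $a$ has two zeros of order $n$. For such systems we control $\nu$ by varying the energy. The next proposition turns a Darboux polynomial into an integral; for polynomial potentials in flat space, compare \cite{MP}.

From now on $F$ is an integral on all energy levels. We assume that its leading term $F_0$, of degree $n\ge2$, is not divisible by $K$.

\begin{prop}\label{nu}
Suppose that one of the following holds.

(a) The metric is that of the round sphere or of the Euclidean plane, and $U$ and the coefficients of $F$ are rational functions of the Cartesian coordinates.

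(b) The metric is $\lambda_0(y)(d\varphi^2+dy^2)$ with $\lambda_0$ non-constant, $F_0$ is a polynomial in $p_\varphi$ and $K$, and the reflection $\varphi\to-\varphi$ preserves $U$ and preserves $F$ up to sign. All coefficients are meromorphic near a point with $\varphi=0$.

(c) The metric is Euclidean, all coefficients are analytic, and $F_0$ has constant coefficients.

\noindent
Replace $F$ by its part of the same parity in momenta as $F_0$, which is also an integral. Then either $\nu=0$ on all but finitely many levels, or $F$ is reducible on every level.
\end{prop}

\noindent{\em Proof.}
In case (a) let ${\cal R}$ be the field of complex rational functions on the surface. In the other cases let it be the field of germs of meromorphic functions at a point, with $\varphi=0$ in case (b). Let $D\in{\cal R}[p_1,p_2]$ be the greatest common divisor of the coefficients of $dH\wedge dF$.

If $D=1$, these coefficients have finitely many common zeros over the algebraic closure of ${\cal R}$. A constant Riemann invariant on the level $E$ gives such a zero with $H=E$. So $\nu=0$ for all but finitely many $E$.

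Let $\deg D>0$. Write $dH\wedge dF=D\,\Xi$, where the coefficients of $\Xi$ are coprime. This form is invariant under the flow, so $D$ divides $\{H,D\}$. The polynomial $D$ is even or odd in momenta. Hence
\begin{equation}\label{cof}
\{H,D\}=c\,D,\qquad\{K,D_0\}=c\,D_0,
\end{equation}
where $D_0$ is the leading term of $D$ and $c$ is a linear form in momenta. We will show that $D_0$ is an integral of $K$, up to a factor from ${\cal R}$.

The polynomial $D_0$ divides the coefficients of $dK\wedge dF_0$. One of them is the Jacobian of $K$ and $F_0$ with respect to the momenta. It does not vanish in the null directions, because $a\not\equiv0$. So $D_0$ is prime to $K$.

Let $Q$ be an irreducible factor of $D_0$. On $Q=0$ the differential $dF_0$ is a multiple of $dK$, and Euler's identity gives $d(F_0^2/K^n)=0$ there. So $Q$ divides $F_0^2-\kappa K^n$ for a constant $\kappa$. We now consider the three cases.

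(a) Here $F_0$ and $K$ are polynomials in the three linear integrals $J=(J_1,J_2,J_3)$, see \cite{Th}. Let $\Gamma\subset\C^3$ be an irreducible cone not contained in $K=0$. The map $J$ sends a general cotangent plane onto a general plane of $\C^3$, which is transversal to $\Gamma$. The fibre of $J$ over a general point of $\Gamma$ is an irreducible conic or a line. Therefore the equation of $\Gamma$ remains irreducible over ${\cal R}$. So $Q$ is a polynomial in $J$, up to a factor from ${\cal R}$.

(b) Here $F_0^2-\kappa K^n$ is a product of factors $p_\varphi$ and $p_\varphi^2-\kappa'K$ with constants $\kappa'\ne0$. If a factor of the second kind splits, its two linear factors are different, and the reflection exchanges them. The reflection preserves $D$ up to a factor from ${\cal R}$, so they enter $D_0$ with equal multiplicities. Thus $D_0$ is a polynomial in $p_\varphi$ and $K$, up to a factor from ${\cal R}$.

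(c) Here $F_0^2-\kappa K^n$ is a product of linear forms with constant coefficients.

So we can normalize $D$ in such a way that $\{K,D_0\}=0$. By (\ref{cof}) we get $c=0$, and $D$ is an integral. Its degree on each level is $\deg D$. This is at most $n$, since $D$ divides the Jacobian of $H$ and $F$ with respect to the momenta. If $\deg D<n$, then $F$ is reducible.

If $\deg D=n$, then all Riemann invariants are constant on each level. The critical values determine the Laurent polynomial (\ref{F}) up to finitely many choices and a rescaling of $P$. So $a_na_{-n}=|a|^2\lambda^n$ is constant, and the metric $\lambda\,dz\,d\bar z$ is flat. Then the level has local linear integrals, and $F$ is reducible again.
\hfill$\Box$

\begin{theo}\label{classes}
Let $H,F$ be an algebraic pair. Let $F$ have degree $n$ and leading term $F_0$ not divisible by $K$, and let it be irreducible on infinitely many energy levels. Then $n\in\{1,2,3,4,6\}$ in each of the following cases.

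(a) The metric is that of the round sphere, and $U$ and the coefficients of $F$ are rational functions.

(b) The metric is an analytic metric of revolution on $S^2$, the coefficients of $U$ and $F$ are analytic, $F_0$ is a polynomial in $p_\varphi$ and $K$, and $\varphi\to-\varphi$ preserves $U$ and preserves $F$ up to sign.

(c) The metric is Euclidean, $F_0$ has constant coefficients, and $x_1,x_2$ are exponentials or cosines of linear functions.
\end{theo}

\noindent{\em Proof.}
We may assume that $n\ge2$ and that $F$ is even or odd in momenta. By Proposition \ref{nu} there is a level on which $F$ is irreducible and $\nu=0$. By Theorem \ref{main} it remains to check that $Z$ is transcendental.

In case (a), $F_0$ is a real polynomial in the angular momenta, so the antipodal map preserves it. Hence this map preserves the divisor of $a$, which excludes the divisor in Proposition \ref{Z}. In case (b), $Z$ is a constant multiple of $\varphi+iy$, and it has infinitely many branches. In case (c), $Z$ is a non-zero linear function. It is changed by one of the common complex periods of $x_1$ and $x_2$, so it has infinitely many branches as a function of $x_1,x_2$.
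\hfill$\Box$

\medbreak
Case (b) includes the Hamiltonians $K+f(y)\cos\varphi$ with $K$ invariant under rotations, which is the form used in \cite{HS}. Thus an algebraic system of this form, with an integral as in (b), has no irreducible integral of degree five or of degree greater than six. Case (c) includes the Toda lattices mentioned in the Introduction. For rational potentials in the plane, Proposition \ref{nu}(a) and Theorem \ref{twelve} give $n\le12$ whenever $F$ has rational coefficients, $F_0$ is not divisible by $K$, and $F$ has a definite parity and is irreducible with $q\ge2$ on infinitely many levels.

\end{document}
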